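\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\ba}{\mathbf a}
\newcommand{\bp}{\mathbf p}
\newcommand{\bm}{\mathbf m}
\newcommand{\by}{\mathbf y}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The joint distribution of Gaussian multiplicative chaos\\ on subintervals of the unit interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute all finite-dimensional distributions of the Gaussian multiplicative chaos measure on $[0,1]$, in the whole subcritical phase and at criticality. Cut the interval into $n$ pieces and place a logarithmic singularity of any integrable weight, possibly zero, at each point of the subdivision. The joint fractional moments of the $n$ masses are then given by an $(n-1)$-fold Mellin--Barnes integral of double Gamma functions against a Virasoro conformal block. The case $n=1$ is the formula of Remy and Zhu. The case without singularities answers a question of Ostrovsky. As an application we find the law of the fraction of the total mass carried by $[0,t]$.
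\end{abstract}

\section{Introduction and main result}

Gaussian multiplicative chaos (GMC), introduced by Kahane \cite{Kah}, is the random measure obtained by exponentiating a log-correlated Gaussian field. On the unit interval the exactly scale invariant model is that of Bacry and Muzy \cite{BM}. The law of its total mass was predicted by Fyodorov, Le Doussal and Rosso \cite{FLR} and by Ostrovsky \cite{O1}, and the prediction was proved by Remy and Zhu \cite{RZ1}. By scaling, their theorem gives the law of the mass of any single subinterval. It does not describe how the masses of different subintervals depend on each other. Ostrovsky \cite{O2} states this as an open question, already for two subintervals.

Several exact results have been obtained since. Remy and Zhu \cite{RZ2} computed the boundary three-point function of Liouville conformal field theory; see \cite{ARSZ} for the theory with a bulk potential. This is a moment of a linear combination of the masses of three arcs, and its order is fixed by the insertion weights. Two adjacent subintervals of $[0,1]$ involve four points, counting infinity, and are not covered. On the circle, Chhaibi and Najnudel \cite{CN} described the whole measure by its Verblunsky coefficients, which give access to Fourier coefficients rather than to masses of arcs. For four or more points the natural tool is the conformal bootstrap. It was proved by Guillarmou, Kupiainen, Rhodes and Vargas \cite{GKRV1,GKRV2} on closed surfaces and by Guillarmou, Rhodes and Wu \cite{GRW1,GRW2} on surfaces with boundary. These works concern insertions subject to Seiberg-type bounds, and in the presence of a boundary potential the analysis of \cite{GRW1} assumes $\gamma<\sqrt2$.

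In this paper we compute the joint law of the masses of any number of subintervals, for all $\gamma\in(0,2]$ and all insertion weights, including the case of no insertion.

We use the normalization of \cite{RZ1}. Let $X$ be the centered Gaussian field on $[0,1]$ with covariance $-2\ln|x-y|$, and set
\[
b=\frac\gamma2,\qquad g=\frac{\gamma^2}4,\qquad \omega=1+g,\qquad \kappa=\frac{2\pi b^{1-g}}{\Gamma(1-g)} .
\]
For $\gamma<2$ let $M(dx)=e^{bX(x)}dx$ be the GMC measure with mean $dx$. For $\gamma=2$ let $M$ be the critical chaos $\lim_{\gamma\uparrow2}\Gamma(1-g)e^{bX(x)}dx$, which exists in probability \cite{APS,Pow}, and put $\kappa=2\pi$. Fix $0=t_0<t_1<\dots<t_n=1$. For $a_0,\dots,a_n>-\omega$ and $\bp\in\C^n$ we study
\begin{equation}\label{Z}
Z(\ba,\bp)=\E\Big[\prod_{j=1}^nM_j^{p_j}\Big],\qquad M_j=\int_{t_{j-1}}^{t_j}\prod_{i=0}^n|x-t_i|^{a_i}M(dx).
\end{equation}
The condition $a_i>-\omega$ is the one under which the masses are finite. Each $M_j$ has all moments of order less than $g^{-1}\min(1,\omega+a_{j-1},\omega+a_j)$, see \cite{HRV,RZ1}. By H\"older's inequality, \eqref{Z} converges absolutely on a convex set of $\bp$ which contains
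\begin{equation}\label{bounds}
g\sum_j(\Re p_j)^+<\min\big(1,\ \omega+\min_i a_i\big).
\end{equation}

Let $\Gamma_b$ be the double Gamma function of \cite{RZ1} (see Appendix \ref{special}), and define
\[
G(x)=\Gamma_b(x/b),\quad S(x)=\frac{G(x)}{G(\omega-x)},\quad
C_a(\ell,\ell')=\frac{G\big(\omega+\frac{a\pm\ell\pm\ell'}2\big)}{G(\omega)G(\omega+a)},\quad \Delta(\ell)=\frac{\omega^2-\ell^2}{4g}.
\]
A sign $\pm$ inside $G$ or $S$ means a product over all choices of signs. In this notation the theorem of \cite{RZ1} says that, for $\gamma<2$, $\ell,\ell'>0$ and $gp<\min(1,\ell,\ell')$,
\begin{equation}\label{RZ}
\E\Big[\Big(\int_0^1x^{\ell-\omega}(1-x)^{\ell'-\omega}M(dx)\Big)^p\Big]
=\frac{\pi\gamma\kappa^p}{\Gamma(-p)}\,\frac{G(-gp)G(\ell-gp)G(\ell'-gp)G(\ell+\ell'-gp)}{G(\omega)G(\ell)G(\ell')G(\ell+\ell'-2gp)} .
\end{equation}

We need one more special function, the conformal block \cite{BPZ,Tes}. Let $\mathsf V_\ell$ be the Verma module of the Virasoro algebra with central charge $1+6\omega^2/g$ and weight $\Delta(\ell)$. It is irreducible unless $\ell=\pm(r+sg)$ with integers $r,s\ge1$. If $\mathsf V_{\ell'}$ is irreducible, there is a unique linear map $\Phi_a$ from $\mathsf V_\ell$ to the graded completion of $\mathsf V_{\ell'}$ with
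\begin{equation}\label{primary}
[L_k-L_0,\Phi_a]=k\,\Delta(\omega+a)\,\Phi_a\quad(k\in\mathbb Z),\qquad \Phi_a^{0,0}=1 .
\end{equation}
Here $\Phi_a^{m',m}$ is the component from level $m$ to level $m'$. Let $\Phi_{a_j}$ go from $\mathsf V_{\ell_j}$ to $\mathsf V_{\ell_{j+1}}$, let $q_j=t_{j-1}/t_j$, and set
\begin{equation}\label{block}
\cF=\sum_{m_2,\dots,m_n\ge0}\cF_\bm\prod_{j=2}^nq_j^{m_j},\qquad
\cF_\bm=\Phi_{a_n}^{0,m_n}\cdots\Phi_{a_2}^{m_3,m_2}\Phi_{a_1}^{m_2,0}.
\end{equation}
The coefficients are rational functions of the parameters. They can be written as explicit finite sums over partitions \cite{AFLT}.

Finally put
\[
\sigma_j=\omega+\sum_{i<j}a_i,\qquad \lambda_j=\sigma_j-2g\sum_{i<j}p_i\qquad(1\le j\le n+1),
\]
fix $\ell_1=\lambda_1$ and $\ell_{n+1}=\lambda_{n+1}$, and consider
\begin{equation}\label{I}
\mathcal I(\ba,\bp)=\int\cF\;\prod_{j=1}^nC_{a_j}(\ell_j,\ell_{j+1})\;
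\prod_{j=2}^n\frac{S\big(\frac{-\lambda_j\pm\ell_j}2\big)S\big(\frac{\lambda_j\pm\ell_j}2-gp_j\big)}{G(\pm\ell_j)}\,
q_j^{\frac{\sigma_j^2-\ell_j^2}{4g}}\,\frac{\pi\,d\ell_j}{2i}.
\end{equation}
By the \emph{arguments} of \eqref{I} we mean those of the factors $S$ and of the numerators of the $C_{a_j}$. At first each $\ell_j$ runs over $i\R$, and $(\ba,\bp)$ lies in the convex tube where all arguments have positive real part. More generally, contours $\ell_j=x_j(y)+iy$, $y\in\R$, with $x_j$ real, smooth, odd and compactly supported, are called \emph{admissible} if no argument meets $(-\infty,0]$ on them.

\begin{theorem}\label{main}
Let $\gamma\in(0,2]$ and $n\ge1$. The integral $\mathcal I$ converges and extends meromorphically to $\C^{2n+1}$. For all $a_0,\dots,a_n>-\omega$ and all $\bp$ in the interior of the set where \eqref{Z} converges absolutely,
\begin{equation}\label{formula}
Z(\ba,\bp)=\frac{\pi\gamma\,\kappa^{p_1+\dots+p_n}}{\prod_{j=1}^n\Gamma(-p_j)}\;
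\frac{S(-gp_1)S(\lambda_1-gp_1)}{G(\lambda_1)G(\omega+\lambda_{n+1})}
\prod_{1\le i<j\le n}\Big(1-\frac{t_i}{t_j}\Big)^{\frac{a_ia_j}{2g}}\;\mathcal I(\ba,\bp).
\end{equation}
If moreover $a_0<a_1+\omega$ and $|\Im\lambda_2|,\dots,|\Im\lambda_{n+1}|$ are distinct and nonzero, then admissible contours exist, and $\mathcal I$ is the absolutely convergent integral \eqref{I} over any of them.
\end{theorem}

The right side of \eqref{formula} is read as a single meromorphic function, so removable singularities are filled in. For $n=1$ there is no integral and \eqref{formula} is \eqref{RZ}. Taking some $p_j=0$ covers non-adjacent intervals. For $\ba=0$ and imaginary $\bp$, the last sentence of the theorem gives the characteristic function of $(\ln M([t_{j-1},t_j]))_{j\le n}$ at almost every point as a convergent integral, with no analytic continuation.

\subsection{Strategy of the proof}

When the $p_j$ are positive integers, \eqref{Z} is a Dotsenko--Fateev integral \cite{DF}. If the ratios $q_j$ are small, each integration variable lives at the scale of one end of its interval. This suggests writing $p_j=v_{j-1}+u_j$ and attaching to $t_j$ a joint moment of order $(u_j,v_j)$ of the masses on its two sides. Formula \eqref{formula} has this form, with the sum over $v_{j-1}$ replaced by an integral over $\ell_j=\lambda_j-2gv_{j-1}$.

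In Section \ref{shift} we compute the joint moment attached to one point, using the hypergeometric observables of \cite{RZ1}. It is a product of double Gamma functions, and it is a Mellin transform of a special case of the three-point function of \cite{RZ2}. In Section \ref{transfer} we glue the points together by diagonalizing a transfer operator in the variable $\ln x$. This scheme is that of \cite{GKRV1,GKRV2,GRW1,GRW2}. We give a complete proof in our setting; it uses only bounded operators and so applies for all $\gamma<2$. In Section \ref{proof} we obtain \eqref{formula} for strong insertions and then remove the restrictions on $\ba$ and $\bp$. This needs a quantitative bound on $\cF$ off the imaginary axes. For convergence and analyticity of blocks see also \cite{GKRV1,BGKRX} and the work of Ghosal, Remy, Sun, Sun and Wu described in \cite{GRW1}. Formula \eqref{RZ} is used as an input. No result from the bootstrap literature is assumed.

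\subsection{The ratio of two masses}

Let $R_t=M([0,t])/M([t,1])$, so that $R_t/(1+R_t)$ is the fraction of the mass in $[0,t]$. The following moments determine its law.

\begin{corollary}\label{ratio}
Let $\gamma<2$, $0<t<1$ and $\frac\omega{2g}<\Re p<\frac1g$. Put $A(p)=\frac{S(-gp)}{\Gamma(p)\Gamma(-p)S(gp)}$. Then
\[
\E[R_t^p]=\frac{\pi^2\gamma A(p)}{G(\omega)^5G(2\omega)}\int_0^\infty
\frac{\big|G(\frac{\omega+iy}2)G(\frac{3\omega+iy}2)\big|^4}{|G(iy)|^2}\,
S\Big(gp-\frac{\omega\pm iy}2\Big)\,t^{\Delta(iy)}\cF\,dy ,
\]
where $\cF=1+\frac12\Delta(iy)t+\cdots$ is the block with four external weights zero. As $t\to0$,
\[
\E[R_t^p]\sim\frac{16g\pi^{9/2}G(3\omega/2)^4}{G(\omega)^7G(2\omega)}\,A(p)\,S\Big(gp-\frac\omega2\Big)^2\;\frac{t^{\omega^2/4g}}{(\ln 1/t)^{3/2}} .
\]
\end{corollary}

\begin{proof}
Take $n=2$, $\ba=0$ and $\bp=(p,-p)$. Then $\lambda_1=\lambda_3=\omega$, $\lambda_2=\omega-2gp$, the straight contour is allowed, and $S(\frac{\omega\pm iy}2)=1$. For the asymptotics, rescale $y$ by $(\ln1/t)^{-1/2}$ and use \eqref{Gzero}. Proposition \ref{blockbound} justifies dominated convergence.
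\end{proof}

The exponent $3/2$ is the one predicted in \cite{CLRS} for the termination point transition; see \cite{BW} for a rigorous analogue on the sphere.

\section{The shift equations for two intervals}\label{shift}

Until Subsection \ref{critical} we assume $\gamma<2$. Let $B$ be a two-sided Brownian motion with $\E B_s^2=2|s|$. Let $Y_k$, $k\ge1$, be stationary Ornstein--Uhlenbeck processes with covariance $\frac2ke^{-k|s-s'|}$, all these processes being independent. Put $Y=\sum_kY_k$, and let $\mu_Y(ds)=e^{bY(s)}ds$ be the associated chaos, with mean $ds$. The formula $X(e^s)=B_s+Y(s)$ extends $X$ and $M$ to $(0,\infty)$, with covariance
\begin{equation}\label{cov}
\mathsf C(x,y)=-2\ln|x-y|+2\ln(x\vee1)+2\ln(y\vee1).
\end{equation}
For real $N$ let $\hat M_N(dx)=(x\vee1)^{-2g(N-1)}M(dx)$.

\subsection{The loop equation}

Let $F(m_1,m_2)$ be either $m_1^um_2^v$ with real $u+v=N$, or $(\mu m_1+\mu'm_2)^N$ with $\mu>0$, $\mu'\ge0$. Let $w$ be a product of a smooth positive function and of real powers of $x$ and $|x-t|$, where $t=1$ or $t<0$. Take either $0<r<1<r'<\infty$ or $(r,r')=(0,\infty)$; in the second case we omit the smooth factor. For $h$ bounded on $(r,r')$ set
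\[
\mathcal Z(h)=\E\,F\Big(\int_r^1we^h\,d\hat M_N,\ \int_1^{r'}we^h\,d\hat M_N\Big),\qquad
\langle[h_1]\cdots[h_k]\rangle=\partial_{\epsilon_1}\cdots\partial_{\epsilon_k}\mathcal Z\Big(\sum\epsilon_ih_i\Big)\Big|_{\epsilon=0}.
\]
We assume that the two masses and $\mathcal Z(0)$ are finite. By homogeneity $[1]$ acts as multiplication by $N$. For an $N$-fold integral, $[h]$ would be $\sum_ih(x_i)$.

\begin{lemma}\label{loop}
Let $\xi$ be smooth on $(0,\infty)$, with $\xi'$, $\xi/x$ and $\xi w'/w$ bounded on $(r,r')$. Suppose that $\frac{\xi(x)-\xi(y)}{x-y}=\sum_ih_i(x)\tilde h_i(y)$, a finite sum with $h_i,\tilde h_i$ bounded on $(r,r')$. Suppose also that $\xi(1)=0$, or else that $w$ is smooth at $1$ and $F$ depends only on $m_1+m_2$. Then
\[
\Big\langle[\omega\xi'+\xi w'/w]-g\sum_i[h_i][\tilde h_i]\Big\rangle=\big(\xi(r)\partial_r+\xi(r')\partial_{r'}\big)\mathcal Z(0)
\]
as distributions in $(r,r')$. If $(r,r')=(0,\infty)$ the right side is replaced by zero.
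\end{lemma}

The proof is in Appendix \ref{gmc}.

\subsection{A product formula}

Given $z\in\{1,-1\}$, $\ell,\ell'>0$ and real $a$, set
\begin{equation}\label{Nw}
N=\frac{a+\ell+\ell'}{2g},\qquad w(x)=x^{\ell-\omega}|x-z|^a .
\end{equation}
Let $J_-$ and $J_+$ be the masses of $(0,1)$ and $(1,\infty)$ under $w\hat M_N$. In the variable $s=\ln x$ this measure is
\begin{equation}\label{smeasure}
e^{-\ell s^--\ell's^+}(1-ze^{-|s|})^ae^{bB_s}\mu_Y(ds).
\end{equation}
Apply Lemma \ref{mobius} with $\psi(x)=x/(1-x)$. For $z=-1$ and $N<0$ it turns \eqref{RZ} into
\begin{equation}\label{exterior}
\Gamma(-N)\,\E[(J_-+J_+)^N]=\pi\gamma\kappa^N\frac{G\big(\frac{-a\pm\ell\pm\ell'}2\big)}{G(\omega)G(-a)G(\ell)G(\ell')}.
\end{equation}
For $z=1$ and $u+v=N$ it shows that $\E[J_-^uJ_+^v]$ is $2^{aN}$ times the moment \eqref{Z} for the points $(0,\frac12,1)$ and the weights $(\ell-\omega,a,\ell'-\omega)$. By Lemma \ref{analytic}, it is therefore analytic in the parameters.

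\begin{proposition}\label{two}
Let $z=1$, $u+v=N$ and $g(\Re u)^++g(\Re v)^+<\min(1,\ell,\ell',\omega+a)$. Then
\begin{equation}\label{V}
\Gamma(-u)\Gamma(-v)\,\E[J_-^uJ_+^v]=(\pi\gamma)^2\kappa^N\frac{C_a(\ell,\ell')}{G(\ell)G(\ell')}\,S(-gu)S(\ell-gu)S(-gv)S(\ell'-gv).
\end{equation}
\end{proposition}

\begin{proof}
By analyticity we may fix $u,v>0$ with $N<\min(1,\frac1g-1)$. By continuity in $\gamma$ we may take $g$ irrational. Write $\ell_*=\omega+a$ and $V(\ell,\ell_*,\ell')=\E[J_-^uJ_+^v]$. We work on the triangle
\[
\mathcal T=\{\ell,\ell_*,\ell'>gN,\quad \ell+\ell_*+\ell'=\omega+2gN\}.
\]
The numerator of $C_a(\ell,\ell')$ is $G(\omega+gN)G(\ell_*-gN)G(\omega-\ell+gN)G(\omega-\ell'+gN)$. Hence the right side of \eqref{V} is finite and nonzero on $\mathcal T$. Let $\rho$ be the left side divided by the right side.

\medskip\noindent$\diamond$ \emph{The shift equations.}
Let $\chi\in\{g,1\}$, and let $\ell,\ell_*,\ell'>gN$ have sum $\omega+2gN-\chi$. For $t<0$ let $U(t)$ be the joint moment of order $(u,v)$ of the two masses for the weight $x^{\ell-\omega}|x-1|^a(x-t)^\chi$. Apply Lemma \ref{loop} with $\xi(x)=x(x-1)h(x)$, where $h(x)=1/(x-t)$. We have
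\[
\frac{\xi(x)-\xi(y)}{x-y}=1-t(t-1)h(x)h(y),\qquad U'=-\chi\langle[h]\rangle,\qquad U''=\langle\chi^2[h]^2-\chi[h^2]\rangle .
\]
Since $\omega-\chi=g/\chi$, the result is
\[
\frac g{\chi^2}\,t(t-1)U''-\frac1\chi\big((\ell-\omega+\chi)(t-1)+(a+\chi)t\big)U'+N(\ell+a+\chi-gN)U=0 .
\]
Put $\alpha=\chi\ell/g$ and $\beta=\chi\ell_*/g$. This is the hypergeometric equation with $A=-\chi N$, $C=1-\alpha$ and $C-A-B=\beta$. For $\alpha\notin\mathbb Z$ there is thus a real constant $K$ with
\[
U(t)=V(\ell+\chi,\ell_*,\ell')\,{}_2F_1(A,B;C;t)+K(-t)^\alpha\,{}_2F_1(A+\alpha,B+\alpha;1+\alpha;t).
\]
For $\Im t>0$ both masses have argument in $(-\pi\chi,0)$, so the expectation defining $U$ is holomorphic there. Since $u,v>0$, dominated convergence gives $U(1+i0)=e^{-i\pi\chi u}V(\ell,\ell_*+\chi,\ell')$. We evaluate the last display at $1+i0$ by Gauss's formula, multiply by $e^{i\pi\alpha}$, and take imaginary parts. This eliminates $K$:
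\[
\sin\big(\pi(\alpha-\chi u)\big)\,V(\ell,\ell_*+\chi,\ell')
=\frac{\pi\,\Gamma(\beta)}{\Gamma(\alpha)\Gamma(1-\alpha+\chi N)\Gamma(\beta-\chi N)}\,V(\ell+\chi,\ell_*,\ell').
\]
By \eqref{Gshift} the right side of \eqref{V} satisfies the same relation. So $\rho$ takes equal values at points of $\mathcal T$ that differ by $\chi(1,-1,0)$.

If $\ell'$ is close to $gN$, then $\ell$ ranges over an interval of length close to $\omega-gN>1$. On it $\rho$ is analytic and $g$-periodic, so it extends to a $g$-periodic analytic function on $\R$. The extension is invariant under the shift by $1$ on an open set, hence everywhere, and so it is constant. By analyticity $\rho$ is constant in the direction $(1,-1,0)$ on all of $\mathcal T$. The symmetry $s\mapsto-s$ of \eqref{smeasure} gives the direction $(0,-1,1)$. Thus $\rho$ is constant.

\medskip\noindent$\diamond$ \emph{The constant.}
Take the point of $\mathcal T$ with $a=-2g$ and $\ell=\ell'=g(N+1)$. We claim that $J_-/(J_-+J_+)$ is uniform on $(0,1)$ under the law weighted by $(J_-+J_+)^N$. This is a form of the resampling property of quantum disks \cite{DMS}, and we prove it directly.

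Let $m_1(t),m_2(t)$ be the masses of $(0,t)$ and $(t,\infty)$ under $x^{\ell-\omega}\hat M_{N+1}$. For $\varphi\in C_c^\infty(0,1)$ let $F=(m_1+m_2)^{N+1}\varphi(\frac{m_1}{m_1+m_2})$. Then $|F|\le C(m_1m_2)^\theta$ with $\theta=\frac{N+1}2<1$. Cutting the $s$-axis into unit intervals and using subadditivity,
\[
\E[(m_1(1)m_2(1))^\theta]\le C\Big(\sum_{k\ge0}e^{(g\theta^2-\ell\theta)k}\Big)^2\E[\mu_Y([0,1])^{N+1}]<\infty .
\]
By Lemma \ref{mobius} for dilations, $\E F(m_1(t),m_2(t))$ does not depend on $t$. The increment of $F$ between $t=1$ and $t=2$ equals $\int_1^2(\partial_1-\partial_2)F\,dm_1(t)$. Girsanov's theorem at the point $t$ inserts the factor $|x-t|^{-2g}$, and a dilation then gives
\[
0=\int_1^2\frac{dt}t\;\E\Big[(J_-+J_+)^N\varphi'\Big(\frac{J_-}{J_-+J_+}\Big)\Big].
\]
This proves the claim. Consequently $V=\frac{\Gamma(1+u)\Gamma(1+v)}{\Gamma(1+N)}\E[J_-^N]$ at this point.

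At the same point, \eqref{Gshift} gives $S(-gu)S(\ell'-gv)=\Gamma(-u)\Gamma(1+u)/2\pi$, and likewise with $u,v$ exchanged. So the value of $V$ predicted by \eqref{V} is also $\Gamma(1+u)\Gamma(1+v)$ times a function of $N$. As $v\to0$ we have $S(-gv)/\Gamma(-v)\to1/(\pi\gamma)$, and the prediction becomes formula \eqref{RZ} for $\E[J_-^N]$. Hence $\rho=1$.
\end{proof}

\section{The transfer operator}\label{transfer}

\subsection{Definitions and estimates}

Let $\mathfrak F$ be the $L^2$ space of the law of $(Y_k(0))_{k\ge1}$, and let $-\mathsf N$ be the generator of $(Y_k(s))_k$. The eigenvalues of $\mathsf N$ are the integers $m\ge0$, with multiplicity the number of partitions of $m$. Below, $f$ and $f'$ are eigenvectors of $\mathsf N$, with eigenvalues $m_f$ and $m_{f'}$. Let $\cH=L^2(\R,dc;\mathfrak F)$, with bilinear pairing $(\cdot,\cdot)$, and let
\[
\eta=b/8,\qquad \cH_+=e^{-\eta|c|}\cH,\qquad\cH_-=e^{\eta|c|}\cH .
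\]
Under $\mathbf E=\int dc\,\E$, the process $\Xi_s=(c+B_s,(Y_k(s))_k)$ is stationary, reversible and Markov. Let $\nu(ds)=e^{b(c+B_s)}\mu_Y(ds)$. For $\mu\ge0$ the formula
\[
(\phi',K_\mu^T\phi)=\mathbf E\big[\phi(\Xi_0)\,e^{-\mu\nu[0,T]}\,\phi'(\Xi_T)\big]
\]
defines a strongly continuous self-adjoint contraction semigroup $K_\mu^T=e^{-TH_\mu}$ on $\cH$. Here $H_0=-\partial_c^2+\mathsf N$. We write $K_\mu=K_\mu^1$.

For $\tau>0$ we also define an insertion operator $O=O_\tau$ by
\[
(\phi',O\phi)=\mathbf E\Big[\phi(\Xi_{-\tau})\;e^{-ac/\gamma}\,{:}e^{-\frac a\gamma\sum_kz^kY_k(0)}{:}\;e^{-\mu\nu[-\tau,0]-\mu'\nu[0,\tau]}\;\phi'(\Xi_\tau)\Big].
\]
For real $a$, the Wick exponential stands for the Girsanov shift $Y_k(s)\mapsto Y_k(s)-\frac a{bk}z^ke^{-k|s|}$, which multiplies $\nu$ by $(1-ze^{-|s|})^a$. We use two cases:
\[
\text{(I)}\ \ z=1,\ -\omega<a<-\tfrac g2,\ \mu>0,\ \mu'\ge0;\qquad\quad
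\text{(II)}\ \ z=-1,\ \Re a<-\tfrac g2,\ \mu=\mu'>0 .
\]
In both cases the insertion can be written with ordinary random variables that depend only on the time interval $[-\tau,\tau]$.

In case (I), split $Y(0)$ into its conditional expectation given $(Y_k(\pm\tau))_k$, which has finite variance, and an independent remainder. Keep the Wick exponential of the first part. The second part only multiplies $\nu$ on $[-\tau,\tau]$ by a deterministic weight at least $1$.

In case (II), note that $c+B_s+\sum_kY_k(s)\cos k\theta$ is the free boundary Gaussian free field on $\R\times[0,\pi]$. The rest of the integrand depends only on its values on $\{\theta=0\}$ and $\{s=\pm\tau\}$. Let $c+\zeta$ be its average on a small half-circle around $(0,\pi)$. By the mean value property, the insertion may be replaced by $e^{C_0a^2}e^{-a(c+\zeta)/\gamma}$ for a real constant $C_0$. This also defines $O$, holomorphically, for complex $a$.

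\begin{lemma}\label{est}
Let $\mu>0$ and $T>0$.
\begin{enumerate}
\item[(i)] $e^{\alpha c}K_\mu^Te^{\alpha'c}$ is bounded if $\alpha+\alpha'\ge0$. If $\alpha+\alpha'=0$, its norm is at most $e^{\alpha^2T}$.
\item[(ii)] $e^{\alpha c}(K_0-K_\mu)e^{\alpha'c}$ is bounded if $-2\eta\le\alpha+\alpha'\le0$.
\item[(iii)] $e^{-\eta|c|}K_\mu^T$ is Hilbert--Schmidt, and $e^{\eta c}K_\mu$ is compact.
\item[(iv)] $O$ is bounded from $\cH_-$ to $\cH_+$, and is Hilbert--Schmidt on $\cH$.
\item[(v)] $H_\mu$ has no eigenvalue.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R$ be a function of $c$ and of the paths. Apply Cauchy--Schwarz in $c$, then H\"older's inequality and Gaussian hypercontractivity. This gives
\[
\big|\mathbf E[\phi(\Xi_s)R\,\phi'(\Xi_{s+T})]\big|\le\big\|\sup_c|R|\big\|_{L^{2/(1-e^{-T})}}\,\|\phi\|\,\|\phi'\| .
\]
The variable $\sup_{[0,T]}|B|$ has all exponential moments, and $\mu_Y([0,T])$ is integrable and has all negative moments. The boundedness in (i) and (iv) follows from $e^{-x}\le C_\theta x^{-\theta}$ for $\theta\ge0$; in (iv) we use $-\Re a/\gamma>2\eta$. Part (ii) follows from $1-e^{-x}\le x^\theta$ for $0\le\theta\le\frac14$, since $2/(1-e^{-1})<4$.

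The kernel of $K_\mu^T$ lies between $0$ and that of $K_0^T=e^{T\partial_c^2}\otimes e^{-T\mathsf N}$. This gives the norm bound in (i) and the first claim of (iii). By (i) with $\alpha=2\eta$, the operator $e^{\eta c}K_\mu$ is the norm limit of the compact operators $\mathbf 1_{|c|<L}e^{\eta c}K_\mu$. The identity $O_\tau=K_{\mu'}^{\tau/2}O_{\tau/2}K_\mu^{\tau/2}$ completes (iv).

For (v), let $R_\mu=(H_\mu+1)^{-1}=\int_0^\infty e^{-T}K_\mu^T\,dT$. It is bounded and weakly holomorphic, hence norm holomorphic, in $\Re\mu>0$. Keeping finitely many $Y_k$ and truncating, we obtain bounded potentials $V_j\ge0$ with $\int_0^TV_j(\Xi_s)ds\to\nu[0,T]$ in probability. So $R_\mu$ is the weak limit of $(H_0+1+\mu V_j)^{-1}$. For real $\phi\ne0$, the function $\mu\mapsto(\phi,R_\mu\phi)$ is therefore convex. It is positive and tends to zero at infinity, so its derivative is strictly negative.

Suppose that $\phi$ is an eigenvector of $R_\mu$. Its translate $\phi_{\mu'}(c)=\phi(c+b^{-1}\ln(\mu'/\mu))$ is an eigenvector of $R_{\mu'}$ with the same eigenvalue. Hence $(\phi_{\mu'},(R_{\mu'}-R_\mu)\phi)=0$. Dividing by $\mu'-\mu$ and letting $\mu'\to\mu$ shows that the derivative vanishes, a contradiction.
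\end{proof}

\subsection{The Parseval formula}

For $0<\Re\ell<g/4=\gamma\eta$ put
\[
e_{\ell,f}=e^{-\ell c/\gamma}f\in\cH_-,\qquad E=m_f-\frac{\ell^2}{4g},\qquad\psi_{\ell,f}(T)=e^{ET}K_\mu^Te_{\ell,f}.
\]
We have $K_0^Te_{\ell,f}=e^{-ET}e_{\ell,f}$. By Lemma \ref{est}(ii), $d=(K_0-K_\mu)e_{\ell,f}$ belongs to $\cH$, and $\psi(T+1)-\psi(T)=-e^{E(T+1)}K_\mu^Td$. So for large $\Re\zeta$ the Laplace transform $\hat\psi$ satisfies
\begin{equation}\label{laplace}
(1-e^{-\zeta})\hat\psi(\zeta)=\int_0^1e^{-\zeta T}\psi(T)\,dT-e^{E-\zeta}(H_\mu-E+\zeta)^{-1}d .
\end{equation}
If $\ell\notin\R$, then $\hat\psi$ extends to a strip around the real axis, with values in $\cH_-$. Its only possible singularity there is a simple pole at $0$, with residue
\begin{equation}\label{Psi}
\Psi^\mu_{\ell,f}=\int_0^1\psi(T)\,dT-e^E(H_\mu-E)^{-1}d .
\end{equation}
This is holomorphic in $\ell$ wherever $E\notin[0,\infty)$. For $f=1$ this includes real $\ell$, and then telescoping gives
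\begin{equation}\label{Psilim}
\Psi^\mu_{\ell,1}=\lim_{j\to\infty}\int_j^{j+1}\psi(T)\,dT .
\end{equation}
For $\mu=0$ we have $\Psi^0_{\ell,f}=e_{\ell,f}$.

\begin{proposition}\label{parseval}
Let $\mu>0$ and $\phi\in\cH_+$, and let $f$ run over a real orthonormal eigenbasis of $\mathsf N$. The limits
\[
\cW_\mu\phi(y,f)=\lim_{\epsilon\downarrow0}\,(\phi,\Psi^\mu_{\ell,f}),\qquad \ell=\sqrt{-y^2+i\epsilon},
\]
exist locally in $L^2$ on $\{y>0:\ y^2/4g\notin\mathbb Z\}$. The map $\cW_\mu$ extends to an isometry from $\cH$ into $L^2(\R_+,\frac{dy}{2\pi\gamma};\mathfrak F)$, and $K_\mu^T=\cW_\mu^*e^{-T(\mathsf N+y^2/4g)}\cW_\mu$.
\end{proposition}

\begin{proof}
Let $I\subset(0,\infty)\setminus\mathbb Z$ be a compact interval. Let $E=x-i\epsilon$ with $x\in I$ and $\epsilon>0$ small. Set
\[
r=(H_\mu-E)^{-1}\phi,\qquad\phi_E=\int_0^1e^{ET}K_\mu^T\phi\,dT,\qquad\mathcal E=1+\|e^{\eta c}K_\mu r\|.
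\]
The operator $e^{\eta c}K_\mu$ is compact and $H_\mu$ has no eigenvalue. By Plancherel's formula and the RAGE theorem \cite[Theorem XI.115]{RS},
\[
\epsilon\int_\R\|e^{\eta c}K_\mu r\|^2dx=2\pi\epsilon\int_0^\infty e^{-2\epsilon t}\|e^{\eta c}K_\mu e^{itH_\mu}\phi\|^2dt\longrightarrow0 .
\]
Thus $\epsilon\int_I\mathcal E^2dx\to0$.

We have $r=\phi_E+e^EK_\mu r$, so $\|e^{\eta c}r\|\le C\mathcal E$. By Lemma \ref{est}(ii) the vector
\[
h=(1-e^EK_0)r=\phi_E-e^E(K_0-K_\mu)r
\]
satisfies $\|h\|_{\cH_+}\le C\mathcal E$. The functions $\hat h_f(\zeta)=(h,e^{-\zeta c}f)$ are therefore holomorphic for $|\Re\zeta|<\eta$. Let $k=\sqrt{m_f-E}$, with $\Re k>0$. The Fourier transform in $c$ of the $f$-component of $r$ is
\[
\hat h_f(\zeta)\big/\big(1-e^{\zeta^2-k^2}\big),\qquad\zeta\in i\R .
\]
For $m_f>x$ the denominators are uniformly bounded below, so these components contribute $O(\mathcal E)$ to $\|r\|$.

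For each of the finitely many $f$ with $m_f<x$, the only zeros of the denominator that approach $i\R$ as $\epsilon\to0$ are $\pm k$. By \eqref{Psi}, $\hat h_f(k)=(\phi,\Psi^\mu_{\gamma k,f})$. Also $\hat h_f(-k)=(r,(1-e^EK_0)e^{kc}f)=0$; this pairing is legitimate because $r$ and $e^{\eta c}r$ both lie in $\cH$. Hence the Fourier transform equals $\hat h_f(k)/(2k(k-\zeta))$, up to an error $O(\mathcal E)$ in $L^2$. Since $\epsilon=2\Re k\,\Im k$, we obtain
\[
\sqrt{\frac\epsilon\pi}\,\|r\|=\Big(\sum_{m_f<x}\frac{\Im k}{4\pi|k|^2}\,|(\phi,\Psi^\mu_{\gamma k,f})|^2\Big)^{1/2}+O(\sqrt\epsilon\,\mathcal E).
\]

By Stone's formula the $L^2(I)$ norm of the left side tends to $\|\mathbf 1_I(H_\mu)\phi\|$. So the holomorphic functions $E\mapsto(\phi,\Psi^\mu_{\gamma k,f})$ have bounded $L^2$ norms on horizontal segments. They are thus locally in the Hardy class $H^2$, and converge in $L^2_{\rm loc}$ at the boundary. Putting $x=m_f+y^2/4g$ in the limit gives
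\[
\|\mathbf 1_I(H_\mu)\phi\|^2=\sum_f\int_0^\infty\mathbf 1_I(m_f+y^2/4g)\,|\cW_\mu\phi(y,f)|^2\frac{dy}{2\pi\gamma}.
\]
The spectral measure has no atoms, so this identifies it completely. Polarization concludes the proof.
\end{proof}

\subsection{Matrix elements of an insertion}

We recall the free field representation \cite{DF,KR}. On $\mathfrak F$ put $A_k=i\sqrt2\,\partial/\partial Y_k$ and $A_{-k}=A_k^*$ for $k\ge1$, and
\[
A_0=-\frac{i(\ell-\omega)}{\sqrt{2g}},\qquad L_k=\frac12\sum_j{:}A_jA_{k-j}{:}-\frac{i\omega}{\sqrt{2g}}(k+1)A_k .
\]
This makes $\mathfrak F$ a Virasoro module $\mathfrak F_\ell$ with $L_0=\Delta(\ell)+\mathsf N$. For $\ell\notin\R$ the module $\mathsf V_\ell$ is irreducible, and comparing dimensions gives $\mathfrak F_\ell\cong\mathsf V_\ell$. With $e=-ia/\sqrt{2g}$, the vertex operator
\[
\mathcal V_a(x)=x^{eA_0}\exp\Big(e\sum_{k\ge1}A_{-k}\frac{x^k}k\Big)\exp\Big(-e\sum_{k\ge1}A_k\frac{x^{-k}}k\Big)
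\]
goes from $\mathfrak F_\ell$ to $\mathfrak F_{\ell+a}$. It satisfies $[L_k,\mathcal V_a(x)]=(x^{k+1}\partial_x+(k+1)\Delta(\omega+a)x^k)\mathcal V_a(x)$. For $a=-2g$ the weight $\Delta(\omega+a)$ equals $1$.

For real $a$ and $0<\ell,\ell'<g/4$, the number $N$ in \eqref{Nw} is negative, and we define
\[
\cA(\ell,\ell')=\Gamma(-N)\,\E[(\mu J_-+\mu'J_+)^N].
\]
This function is explicit. In case (II) it is $\mu^N$ times \eqref{exterior}. In case (I) with $\mu'=0$ it is given by \eqref{RZ}. In case (I) with $\mu'>0$, the Mellin--Barnes form of the binomial theorem gives
\begin{equation}\label{AMB}
\cA(\ell,\ell')=\int_{\Re u=\Re N/2}\mathsf B(u,N-u)\,\mu^u\mu'^{\,N-u}\frac{du}{2\pi i},
\end{equation}
where $\mathsf B(u,v)$ is the right side of \eqref{V}. For $0\le\Re\ell,\Re\ell'<g/4$, the four arguments of $S$ in \eqref{AMB} have real part in $(0,\omega/2)$. So these factors decay exponentially, by \eqref{Sasym}. In all cases the explicit formula continues $\cA$ holomorphically to this range of $\ell,\ell'$, and in case (II) to complex $a$.

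\begin{proposition}\label{ward}
Let $\ell,\ell'\notin\R$ have real parts in $(0,g/4)$, and view $\Phi_a$ as a map from $\mathfrak F_\ell$ to $\mathfrak F_{-\ell'}$. With $E=m_f-\ell^2/4g$ and $E'=m_{f'}-\ell'^2/4g$,
\begin{equation}\label{element}
(\Psi^{\mu'}_{\ell',f'},O\Psi^\mu_{\ell,f})=b^{-1}e^{-\tau(E+E')}\cA(\ell,\ell')\,z^{m_f+m_{f'}}(f',\Phi_af).
\end{equation}
One may take $\ell$ real if $f=1$, and $\ell'$ real if $f'=1$. If $\mu'>0$, the kernel of $\cW_{\mu'}O\cW_\mu^*$ is the right side of \eqref{element} at $\ell=-iy$, $\ell'=iy'$.
\end{proposition}

\begin{proof}
By holomorphy we may take $a$ real. For $T,T'>\tau$ set
\[
\mathcal Q_{f,f'}(T,T')=e^{\tau(E+E')}\big(\psi_{\ell',f'}(T'-\tau),\,O\,\psi_{\ell,f}(T-\tau)\big),
\]
where $\psi_{\ell',f'}$ is built with $\mu'$. Extend this bilinearly in $f,f'$.

\medskip\noindent$\diamond$ \emph{An identity at finite times.}
First let $\ell,\ell'$ be real. We use the notation of Lemma \ref{loop}, with the data \eqref{Nw}, $F=(\mu m_1+\mu'm_2)^N$ and $(r,r')=(e^{-T},e^{T'})$. Integrating over $c$ and applying Girsanov's theorem gives
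\begin{equation}\label{QPi}
\mathcal Q_{f,f'}=b^{-1}\Gamma(-N)\langle\Pi_{f,f'}\rangle .
\end{equation}
Here $\Pi_{f,f'}$ is a polynomial in the symbols $[x^j]$, $j\neq0$. Its generating function, obtained from $f={:}e^{\sum\epsilon_jY_j}{:}$ and $f'={:}e^{\sum\epsilon'_jY_j}{:}$, is
\[
\exp\sum_{j\ge1}\frac1j\Big(2\epsilon_j\epsilon'_j+\epsilon_j\big(\gamma[x^{-j}]-az^j/b\big)+\epsilon'_j\big(\gamma[x^j]-az^j/b\big)\Big).
\]

The same polynomial appears in the free field representation. For a positive integer $N$, normal ordering shows that $(f',\mathcal V_a(z)\prod_{i\le N}\mathcal V_{-2g}(x_i)f)$ is, up to a constant phase,
\[
\varrho\,\Pi_{f,f'},\qquad\varrho=\prod_iw(x_i)\prod_{i<j}|x_i-x_j|^{-2g},\qquad[x^j]=\sum_ix_i^j .
\]
This product of operators goes from $\mathfrak F_\ell$ to $\mathfrak F_{\ell+a-2gN}=\mathfrak F_{-\ell'}$. Let $D=L_k-z^kL_0$, with transpose $D^t$, and let $\xi(x)=x^{k+1}-z^kx$. Then $[D,\mathcal V_a(z)]=kz^k\Delta(\omega+a)\mathcal V_a(z)$ and $[D,\mathcal V_{-2g}]=\partial_x(\xi\mathcal V_{-2g})$. Therefore
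\[
\Pi_{f,D^tf'}-\Pi_{Df,f'}-kz^k\Delta(\omega+a)\Pi_{f,f'}=\mathcal D\,\Pi_{f,f'},\qquad
\mathcal D\,\Pi=\varrho^{-1}\sum_i\partial_{x_i}(\xi(x_i)\varrho\,\Pi).
\]
On generating functions, with $h$ a Laurent polynomial,
\[
\mathcal De^{[h]}=\Big([\omega\xi'+\xi w'/w+\xi h']-g\sum_i[h_i][\tilde h_i]\Big)e^{[h]} .
\]
All functions in brackets are Laurent polynomials, because $\xi(z)=0$. So the identity for $\Pi$ is polynomial in the $[x^j]$ and in $[1]=N$. It holds for all large integers $N$, for which finitely many power sums are algebraically independent. Hence it holds for every $N$.

Now apply Lemma \ref{loop} to $we^h$ and differentiate in $h$. With \eqref{QPi} this gives, as distributions,
\begin{equation}\label{finiteward}
\mathcal Q_{f,D^tf'}-\mathcal Q_{Df,f'}-kz^k\Delta(\omega+a)\mathcal Q_{f,f'}
=\big((z^k-e^{-kT})\partial_T+(e^{kT'}-z^k)\partial_{T'}\big)\mathcal Q_{f,f'} .
\end{equation}
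Both sides are holomorphic in $\ell,\ell'$, so \eqref{finiteward} holds for complex $\ell,\ell'$ too.

\medskip\noindent$\diamond$ \emph{Taking residues.}
Let $\ell,\ell'\notin\R$. Let $\theta$ be smooth, zero on a neighborhood of $(-\infty,\tau]$, and equal to $1$ near $+\infty$. Test \eqref{finiteward} against $\theta(T)\theta(T')e^{-\zeta T-\zeta'T'}$ with $\zeta,\zeta'$ large, and continue along the real axes by \eqref{laplace}. The double residue of the transform of $\mathcal Q_{f,f'}$ at $\zeta=\zeta'=0$ is
\[
\mathcal R_{f,f'}=e^{\tau(E+E')}(\Psi^{\mu'}_{\ell',f'},O\Psi^\mu_{\ell,f}).
\]
A term $e^{jT}\partial_T\psi$ contributes a multiple of $(\zeta-j)\hat\psi(\zeta-j)$ plus an entire function of $\zeta$. This is regular at $\zeta=0$ for every integer $j$. The same holds in $T'$, so the right side of \eqref{finiteward} has no double residue.

Thus $z^{m_f+m_{f'}}\mathcal R_{f,f'}$ are the matrix elements of a map obeying the commutation relations in \eqref{primary}. By uniqueness this map is $\mathcal R_{1,1}\Phi_a$. For real $\ell,\ell'$, formulas \eqref{Psilim} and \eqref{QPi} and monotone convergence give $\mathcal R_{1,1}=b^{-1}\cA$. This extends by holomorphy and proves \eqref{element}. The cases with $\ell$ or $\ell'$ real follow by continuity.

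Finally, $O$ and its transpose map $\cH_-$ into $\cH_+$. We may therefore apply Proposition \ref{parseval} first in $\ell'$ and then, in complex conjugate form, in $\ell$. The right side of \eqref{element} is continuous up to $\ell,\ell'\in i\R\setminus\{0\}$, which identifies the kernel.
\end{proof}

\section{Proof of the main result}\label{proof}

We may assume $n\ge2$; for $n=1$ and $\gamma=2$ only Subsection \ref{critical} is needed.

\subsection{An estimate on the conformal block}

With $\Lambda$ as in \eqref{Gasym}, define for $\by\in\R^{n+1}$
\[
W(\by)=\sum_{j=1}^n\Big(2\Lambda\big(\tfrac{y_j+y_{j+1}}2\big)+2\Lambda\big(\tfrac{y_j-y_{j+1}}2\big)-\Lambda(y_j)-\Lambda(y_{j+1})\Big).
\]
With products over integers $r,s\ge1$, let
\[
D_m(\ell)=\prod_{rs\le m}\Big(1-\frac{\ell^2}{(r+sg)^2}\Big),\qquad d_R(\ell)=\prod_{r+sg\le2R}\Big(1-\frac{\ell^2}{(r+sg)^2}\Big).
\]

\begin{proposition}\label{blockbound}
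Let $R,\delta,g_0>0$. There is $C$ such that, for $g\in[g_0,1]$, complex $a_j$ with $|a_j|\le R$, and $\ell_j=x_j+iy_j$ with $|x_j|\le R$,
\[
\Big|\cF_\bm\prod_{j=2}^nd_R(\ell_j)\Big|\le C\exp\big(\delta|\bm|+\delta|\by|^2-W(\by)\big).
\]
\end{proposition}

\begin{proof}
By continuity of $\cF_\bm$ in $g$ we may assume that $g<1$ is irrational. Put $\mathcal N=2+|\bm|+|\by|^2$ and $m_1=m_{n+1}=0$.

\medskip\noindent$\diamond$ \emph{A bound on the imaginary axes.}
The map $\Phi_a$ is unchanged under $a\mapsto-2\omega-a$, so we may assume $\Re a_j\le-\omega$. We use the insertions of type (II) with $\mu=\Gamma(1-g)$. By \eqref{RZ} and scaling, the negative moments of $\mu M([e^{-\tau},1])$ are bounded uniformly in $g$. The same then holds for $\mu\,\mu_Y([-\tau,0])$, so the Hilbert--Schmidt bound of Lemma \ref{est}(iv) is uniform.

By Proposition \ref{ward}, the $n$ kernels \eqref{element} are thus bounded in $L^2$. Multiply them and integrate against $e^{-\tau(y_1^2+y_{n+1}^2)}$. By \eqref{exterior}, \eqref{Gzero} and \eqref{Gasym}, the product of the $n$ factors $|\cA|$ is at least $e^{W(\by)-C\sqrt{\mathcal N}\ln\mathcal N}\prod_{j\le n}|y_jy_{j+1}|$. Since $\tau$ is arbitrary and $\cF_\bm$ is even in each $\ell_j$, for every $\delta>0$ we get
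\begin{equation}\label{L1}
\int_{\R^{n+1}}|\cF_\bm(i\by)|\,e^{W(\by)-\delta\mathcal N}\prod_jy_j^2\,d\by\le C_\delta\qquad\text{for all }\bm .
\end{equation}

\medskip\noindent$\diamond$ \emph{Reduction to a polynomial.}
We claim that $P=\cF_\bm\prod_j\ell_j^2D_{m_j}(\ell_j)$ is a polynomial in the $\ell_j$ of degree $d=O(\mathcal N\ln\mathcal N)$. In Poincar\'e--Birkhoff--Witt bases, \eqref{primary} shows that $\Phi_a^{m',m}$ is the inverse Gram matrix at level $m'$ times a matrix of polynomials of degree at most $m+m'$ in the weights.

The inverse Gram matrix stays bounded as the weight tends to infinity \cite[Lecture 8]{KR}. By Kac's formula, the Gram determinant at level $m$ vanishes only at the weights $\Delta(r+sg)$ with $rs\le m$, which are distinct. The order of vanishing is the number of partitions of $m-rs$. The singular vector at level $rs$ generates a subspace of the kernel of exactly this dimension. Hence the inverse has only simple poles, and the claim follows.

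\medskip\noindent$\diamond$ \emph{Leaving the axes.}
Let $Q$ be the cube with center $\by$ and half-side $\rho=\mathcal N^{1/4}$. The inequalities of Nikolskii and Bernstein, applied in each variable, give
\[
|P(\mathbf x+i\by)|\le C(d+1)^{2n+2}e^{Cd/\rho}\int_Q|P(i\by')|\,d\by' .
\]
We have $|\nabla W|=O(\sqrt{\mathcal N}\ln\mathcal N)$ on $Q$, and for $m\le\mathcal N$,
\[
|\partial_y\ln D_m(iy)|\le\sum_{rs\le m}\frac1{r+sg}\le\sum_{rs\le m}\frac1{2\sqrt{grs}}=O(\sqrt{\mathcal N}\ln\mathcal N).
\]
So $W$ and $\ln D_{m_j}(iy_j')$ vary by $O(\mathcal N^{3/4}\ln\mathcal N)$ on $Q$, and $d/\rho$ has the same bound. By \eqref{L1},
\[
|P(\mathbf x+i\by)|\le C'_\delta\,e^{C\delta\mathcal N-W(\by)}\prod_jD_{m_j}(iy_j),
\]
with $C$ independent of $\delta$. For $\lambda=r+sg>2R$ we have $|\lambda\pm\ell_j|\ge(1-R/\lambda)|\lambda\pm iy_j|$. Dividing by these factors of $D_{m_j}(\ell_j)$ therefore costs only $e^{O(\sqrt{\mathcal N}\ln\mathcal N)}$. The finitely many other factors are accounted for by $d_R$, at polynomial cost. The factors $\ell_j^2$ are removed by the maximum principle near $\ell_j=0$.
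\end{proof}

By Proposition \ref{blockbound}, the series \eqref{block} converges away from its poles. By \eqref{Gasym}, the factors $C_{a_j}$, $S$ and $1/G$ in \eqref{I} together have size at most $e^{W(\by)+o(|\by|^2)}$ away from their poles. The powers of $q_j$ have size $q_j^{y_j^2/4g}$. So for bounded parameters and bounded $\Re\ell_j$, the integrand of \eqref{I} becomes holomorphic, with Gaussian decay, after multiplication by finitely many real affine forms. The integral therefore converges, and Lemma \ref{MB} continues it meromorphically.

\subsection{The formula for strong insertions}

Assume that $a_1,\dots,a_n\in(-\omega,-g/2)$ and that $\lambda_1$ and $-\lambda_{n+1}$ lie in $(0,g/4)$. Then $p=\sum p_j$ is real and negative. Take $\mu_1,\dots,\mu_n>0$ and $\mu_{n+1}=0$. Let $O_j$ be the insertion of type (I) with parameters $a_j,\mu_j,\mu_{j+1}$. Let $T_j=-\ln q_j$, and choose $2\tau<\min T_j$. We compute in two ways the number
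\[
\mathcal X=e^{-\tau(\lambda_1^2+\lambda_{n+1}^2)/4g}
\big(e_{-\lambda_{n+1},1},\ O_nK_{\mu_n}^{T_n-2\tau}O_{n-1}\cdots K_{\mu_2}^{T_2-2\tau}O_1\Psi^{\mu_1}_{\lambda_1,1}\big).
\]

By \eqref{Psilim} and the Markov property, $\mathcal X$ is a limit of expectations under $\mathbf E$ with insertions at the times $\ln t_j$. The integral over $c$ gives $b^{-1}\Gamma(-p)$ and a $p$-th power. Girsanov's theorem produces the weight $\prod_i|x-t_i|^{a_i}$ and two scalar factors, one from $Y$ and one from $B$:
\[
\mathcal X=b^{-1}\prod_{1\le i<j\le n}\Big(1-\frac{t_i}{t_j}\Big)^{-\frac{a_ia_j}{2g}}\prod_{j=2}^nq_j^{-\frac{\sigma_j^2}{4g}}\;\Gamma(-p)\,\E\Big[\Big(\sum_j\mu_jM_j\Big)^p\Big].
\]
On the other hand, we can insert Proposition \ref{parseval} for each $K_{\mu_j}^{T_j-2\tau}$ and use Proposition \ref{ward}. With $\ell_j=-iy_j$ for $2\le j\le n$, the comparison gives
\begin{equation}\label{boot}
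\Gamma(-p)\,\E\Big[\Big(\sum_j\mu_jM_j\Big)^p\Big]=\prod_{1\le i<j\le n}\Big(1-\frac{t_i}{t_j}\Big)^{\frac{a_ia_j}{2g}}
\int_{\R_+^{n-1}}\cF\prod_{j=1}^n\cA_j(\ell_j,-\ell_{j+1})\prod_{j=2}^nq_j^{\frac{\sigma_j^2-\ell_j^2}{4g}}\frac{dy_j}{\pi\gamma^2}.
\end{equation}

Let $N_j=(a_j+\ell_j-\ell_{j+1})/2g$, so that $\sum N_j=p$. For $j<n$ insert \eqref{AMB}, with variables $u_j$ and $v_j=N_j-u_j$. For $j=n$ put $u_n=N_n$; formula \eqref{RZ} then reads
\[
\cA_n=\pi\gamma(\kappa\mu_n)^{u_n}\frac{C_{a_n}(\ell_n,\lambda_{n+1})}{G(\ell_n)G(\omega+\lambda_{n+1})}S(-gu_n)S(\ell_n-gu_n).
\]
The power of $\mu_j$ is $p_j=v_{j-1}+u_j$, where $v_0=0$, and its real part is a negative constant. We take $p_1,\dots,p_{n-1}$ as integration variables in place of $u_1,\dots,u_{n-1}$; the Jacobian is $1$. By \eqref{Sasym} and Proposition \ref{blockbound}, the multiple integral converges absolutely, so we may integrate over $y$ first.

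Over the same vertical lines, the left side of \eqref{boot} equals
\[
\int Z(\ba,\bp)\prod_{j=1}^n\Gamma(-p_j)\mu_j^{p_j}\prod_{j=1}^{n-1}\frac{dp_j}{2\pi i}.
\]
By uniqueness of Fourier transforms, the two integrands in $\bp$ agree. For $2\le j\le n$ we have $\ell_j=\lambda_j-2gv_{j-1}$, and hence
\[
S(-gv_{j-1})S(-\ell_j-gv_{j-1})=S\big(\tfrac{-\lambda_j\pm\ell_j}2\big),\qquad
S(-gu_j)S(\ell_j-gu_j)=S\big(\tfrac{\lambda_j\pm\ell_j}2-gp_j\big).
\]
The numerical constant is $(\pi\gamma)^{2n-1}(\pi\gamma^2)^{1-n}=\pi\gamma\,\pi^{n-1}$. The integrand is even in each $\ell_j$, so each half-line can be replaced by half of the full line. This proves \eqref{formula} on the vertical lines. These lie in the tube where the straight contours apply, so by holomorphy \eqref{formula} holds on a nonempty open set of real $(\ba,\bp)$.

\subsection{General insertions}\label{general}

By Lemma \ref{analytic}, $Z$ is holomorphic in a connected complex neighborhood of the set where $\ba$ is real and \eqref{bounds} holds. So \eqref{formula} holds in this neighborhood. Now fix $\ba$ real. The right side restricts to a meromorphic function of $\bp$, and $Z(\ba,\cdot)$ is holomorphic in the interior of its convex domain of convergence. Hence \eqref{formula} holds in all of this interior.

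Next we identify $\mathcal I$ with the integral over admissible contours. Since the $x_j$ are odd, the contours meet the real axis only at $0$ and avoid the poles of $\cF$. Fix $\Im\bp$ and keep $\ba$ real. The heights at which an argument is real do not depend on $(\ba,\Re\bp,(x_j))$. At those heights admissibility is a strict affine inequality in these data. So the admissible data form a convex set, and this set contains data with straight contours in the initial tube. Along a segment in this set, the integral is holomorphic in the parameters for fixed contours, and locally independent of the contours by Cauchy's theorem. It is therefore the continuation of $\mathcal I$.

It remains to construct admissible contours under the hypotheses of the theorem. For $2\le j\le n+1$ choose a smooth odd function $\theta_j$ with $|\theta_j|\le1$ and $\theta_j(\Im\lambda_j)=1$, the supports being compact and disjoint. For small $\epsilon>0$ put
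\[
x_i=\sum_{j\le i}(\Re\lambda_j+\epsilon)\theta_j+\sum_{j>i}(\Re\lambda_j-a_{j-1}-\epsilon)\theta_j .
\]
Since $\lambda_j-2gp_j=\lambda_{j+1}-a_j$, each argument of $S$ equals $\epsilon/2$ when it is real. For $j\ge2$, each real argument of $C_{a_j}$ is at least $\omega+\frac12(a_j-|a_j+2\epsilon|)$, which is positive because $a_j>-\omega$. The arguments of $C_{a_1}$ are real only at $\ell_2=0$. The smallest is then $\frac12(\omega+a_1-a_0)>0$. This proves Theorem \ref{main} for $\gamma<2$.

\subsection{The critical case}\label{critical}

Proposition \ref{blockbound} includes $g=1$. So the meromorphic continuation of $\mathcal I$ and its description by admissible contours hold at $\gamma=2$. Take $a_i\ge0$ with $a_0<a_1+2$, and imaginary $\bp$ with $|\Im\lambda_2|,\dots,|\Im\lambda_{n+1}|$ distinct and nonzero. Contours admissible at $\gamma=2$ remain admissible for $\gamma$ near $2$.

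Multiply \eqref{formula} by $\Gamma(1-g)^{\sum p_j}$ and let $\gamma\uparrow2$. The left side converges, because the weight is continuous and the critical measure does not charge the points $t_i$. The right side converges by Proposition \ref{blockbound} and dominated convergence. Thus \eqref{formula} holds for these parameters at $\gamma=2$. Lemma \ref{analytic} covers $\gamma=2$, so the first paragraph of Subsection \ref{general} extends it to the whole range. \qed

\appendix

\section{Proof of the lemmas on GMC}\label{gmc}

The first lemma is the M\"obius covariance of \cite{HRV}.

\begin{lemma}\label{mobius}
Let $\psi$ be an increasing M\"obius map from an interval $I\subset(0,\infty)$ into $(0,\infty)$. A functional that is homogeneous of real degree $N$ has the same expectation on the pullback $\psi^*\hat M_N$ as on $(\psi')^{1-g(N-1)}\hat M_N|_I$.
\end{lemma}

\begin{proof}
The field $X$ is the boundary trace of a free boundary Gaussian free field. So $X\circ\psi$ has the law of $X+\zeta$ for a jointly Gaussian variable $\zeta$. By \eqref{cov}, the two covariances differ by $\rho(x)+\rho(y)$, where $\rho=-\ln\psi'+2\ln(\psi\vee1)-2\ln(x\vee1)$. Thus $\rho(x)=\E[X(x)\zeta]+\frac12\E\zeta^2$, and $\psi^*M$ has the law of $\psi'e^{b\zeta-g\rho}M$. Factor out $e^{bN\zeta}$ and apply Girsanov's theorem. This replaces the measure by $\psi'e^{g(N-1)\rho}M$, which gives the claim.
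\end{proof}

The next argument is due to Kupiainen, Rhodes and Vargas \cite{KRV}.

\begin{lemma}\label{analytic}
For $\gamma\in(0,2]$, the function $Z$ extends holomorphically to a complex neighborhood of the set of $(\ba,\bp)$ with $\ba$ real and \eqref{bounds} satisfied.
\end{lemma}

\begin{proof}
Let $M_j^{(r)}$ be the mass $M_j$ with the $e^{-r}$-neighborhoods of the points $t_i$ removed, and let $Z_r$ be the corresponding moment. Extend $X$ to the disc $|x-\frac12|<1$ with covariance $-2\ln|x-y|$. Let $X_r(t_i)$ be its average on the circle of radius $e^{-r}$ around $t_i$. By Girsanov's theorem, both $Z_r$ and $Z_{r+1}$ are moments with no insertion, weighted by ${:}\exp(-\gamma^{-1}\sum a_iX_{r+1}(t_i)){:}$. This extends them to complex $\ba$, and
\[
|Z_{r+1}-Z_r|\le e^{Cr|\Im\ba|^2}\,\E\Big|\prod_j(M_j^{(r+1)})^{p_j}-\prod_j(M_j^{(r)})^{p_j}\Big|,
\]
where the masses on the right are taken at $\Re\ba$.

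Fix a large $r_0$. For $r\ge r_0$ the difference of products is at most
\[
C\prod_j\max\big((M_j^{(r_0)})^{\Re p_j},M_j^{\Re p_j}\big)\,\min\Big(1,\sum_j\frac{M_j^{(r+1)}-M_j^{(r)}}{M_j^{(r_0)}}\Big).
\]
By \eqref{bounds} the first product is in $L^{1+\epsilon}$ for some $\epsilon>0$. By exact scaling, for $0<\theta<1$ the $\theta$-th moment of the increment near $t_i$ is $O(e^{-r\theta(\omega+\Re a_i-g\theta)})$. This decays exponentially when $\theta$ is small. By H\"older's inequality the expectation is $O(e^{-cr})$, locally uniformly in the parameters. So $Z_r$ converges locally uniformly when $\Im\ba$ is small.

For $\gamma=2$, the Girsanov and scaling rules pass to the limit. The moments of order less than $1$ are finite by \eqref{RZ} and Fatou's lemma, and summing the scaling estimate gives the moments with insertions. The same proof applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{loop}]
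We follow the integration by parts of \cite[Section 3]{RZ1}. First let $F\in C_c^2((0,\infty)^2)$, with partial derivatives $F_i,F_{ij}$. Let $w_1,w_2\ge0$ be Lipschitz and compactly supported, and write $M(w)=\int w\,dM$. Mollify $X$, apply Girsanov's theorem, integrate by parts and symmetrize. With $F$ evaluated at $(M(w_1),M(w_2))$, this gives
\begin{equation}\label{ibp}
\E\Big[\sum_iF_i\,M((\xi w_i)')+\frac g2\sum_{i,j}F_{ij}\iint\big(\xi(x)\partial_x+\xi(y)\partial_y\big)\mathsf C(x,y)\,w_i(x)w_j(y)M(dx)M(dy)\Big]=0 .
\end{equation}
The mollification can be removed. Indeed the mollified kernels are uniformly bounded and converge locally uniformly off $\{x=y\}\cup\{x=1\}\cup\{y=1\}$, and $M$ has no atoms. The limiting kernel is
\[
-2\,\frac{\xi(x)-\xi(y)}{x-y}+2\vartheta(x)+2\vartheta(y),\qquad\vartheta(x)=\mathbf 1_{x>1}\,\xi(x)/x .
\]

Take for $w_1,w_2$ the restrictions of $w\,(x\vee1)^{-2g(N-1)}$ to the two intervals, multiplied by cutoffs. At the point $1$ use $\min(1,|x-1|/\epsilon)^A$ with $A$ large and fixed. If $w$ is smooth at $1$ and $F$ depends only on $m_1+m_2$, use a single weight and no cutoff at $1$. If $(r,r')=(0,\infty)$, also use $\min(1,x/\epsilon,1/(\epsilon x))^A$; these weights decay fast enough for \eqref{ibp} to hold by approximation. With these cutoffs $|(\xi w_i)'|\le Cw_i$ uniformly in $\epsilon$, so bounded convergence applies as $\epsilon\to0$.

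At an endpoint $r>0$ use a linear ramp of width $\epsilon$. Its derivative contributes $-\xi(r)\partial_r\E F+O(\epsilon)$ to \eqref{ibp}. The endpoint $r'$ is treated in the same way. These terms converge as distributions in $(r,r')$.

The homogeneous functions $F$ of the lemma satisfy $|m_iF_i|+|m_im_jF_{ij}|\le CF$. Cutting them off smoothly in $\ln m_1$ and $\ln m_2$, we extend the identity to them by dominated convergence. By Euler's relation $\sum_jm_jF_{ij}=(N-1)F_i$, the terms in $\vartheta$ cancel the derivative of $(x\vee1)^{-2g(N-1)}$. Finally,
\[
\langle[h][\tilde h]\rangle=\E\sum_{i,j}F_{ij}M(hw_i)M(\tilde hw_j)+\langle[h\tilde h]\rangle,\qquad\sum_ih_i\tilde h_i=\xi' .
\]
This turns the coefficient $1$ of $\xi'$ into $1+g=\omega$ and gives the stated formula.
\end{proof}

\section{Special functions}\label{special}

The function $G$ is meromorphic and has no zeros. Its poles are the points $-r-sg$ with integers $r,s\ge0$. For $\chi\in\{g,1\}$,
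\begin{equation}\label{Gshift}
\frac{G(x)}{G(x+\chi)}=\frac{\Gamma(\chi x/g)}{\sqrt{2\pi}}\Big(\frac\chi b\Big)^{\frac12-\frac{\chi x}g},\qquad S(x+\chi)=2\sin\Big(\frac{\pi\chi x}g\Big)S(x).
\end{equation}
Moreover
\begin{equation}\label{Gzero}
G(\omega/2)=1,\qquad G(x)\sim\frac{b\,G(\omega)}{2\pi x}\quad(x\to0).
\end{equation}
We use two classical asymptotic estimates \cite{Rui}. Uniformly for bounded $x$, $|y|\ge2$, and $g$ in a compact subset of $(0,1]$,
\begin{equation}\label{Gasym}
\ln|G(x+iy)|=\Lambda(y)+O(|y|\ln|y|),\qquad\Lambda(y)=\frac{y^2}{2g}\Big(\ln\frac{|y|}b-\frac32\Big).
\end{equation}
For $x$ in a compact subset of $(0,\infty)$ and all real $y$,
\begin{equation}\label{Sasym}
|S(x+iy)|\le Ce^{\pi(x-\omega/2)|y|/g}.
\end{equation}

We end with a standard continuation lemma for Mellin--Barnes integrals.

\begin{lemma}\label{MB}
Let $f(\ell,\theta)$ be meromorphic on $\C^d\times\C^k$. Suppose that for every $R$ there is a finite product $\Pi$ of real affine forms such that $\Pi f$ is holomorphic on $\{|\Re\ell|<R,\ |\theta|<R\}$ and decays there faster than any power of $|\ell|$. Then every germ $I_x(\theta)=\int_{x+i\R^d}f\,d\ell$, with a contour avoiding the polar hyperplanes, extends meromorphically to $\C^k$.
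\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. The function $I_x$ is meromorphic near every $\theta$ such that $(x,\Re\theta)$ lies on no polar hyperplane involving $\ell$. For each $\theta$, almost every $x$ has this property.

Let $x,x'$ be two such points. Perturb $\theta$ so that distinct polar hyperplanes have distinct traces in $\R^d$, and join $x$ to $x'$ by a path crossing them one at a time. By the residue theorem, $I_x-I_{x'}$ is a finite sum of $(d-1)$-fold integrals of residues. By Cauchy's estimates these residues satisfy the hypothesis of the lemma. So $I_x-I_{x'}$ is the restriction of a meromorphic function on $\C^k$. It follows that $I_x$ continues meromorphically along every path, and the monodromy theorem concludes the proof.
\end{proof}

\end{document}
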